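\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H^1}
\newcommand{\sS}{\mathsf S}
\newcommand{\sP}{\mathsf P}
\newcommand{\ff}{\mathsf f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{\Large\bf The two-dimensional Coulomb plasma:\\ free energy up to surface order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the remainder in the expansion to order $N$ of the free energy of the two-dimensional one-component plasma, at every positive temperature. When the logarithm of the equilibrium density is harmonic, and in particular for the quadratic potential, we prove that the remainder is $O(N^{1/2})$. This is the size of the conjectured surface term, and we show that it is optimal for this class of potentials at every temperature. For general potentials we obtain $O(N^{3/5})$. In both cases the best earlier bound was $O(N^{3/4}\log N)$. The proof combines a bound on the electric potential that holds up to the edge of the droplet, a fractional subadditivity inequality, and conformal invariance.
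\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{One-component plasma}

Consider $N$ unit charges in the plane, repelling each other through $g(z)=-\log|z|$ and confined by a potential $V:\C\to\mathbb R\cup\{+\infty\}$. In the conventions of Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}, their energy and their partition function at inverse temperature $\beta>0$ are
\[
H_{N,V}(\mathbf z)=N\sum_jV(z_j)+\sum_{j\ne k}g(z_j-z_k),\qquad
Z_{N,V}=\int_{\C^N}e^{-\beta H_{N,V}(\mathbf z)}\,d\mathbf z .
\]
The determinantal case is $\beta=1$. We assume that $V$ is lower semicontinuous, is finite on a set of positive capacity, and satisfies, for some $\eps>0$,
\begin{equation}\label{growth}
\liminf_{|z|\to\infty}\big(V(z)-(2+\eps)\log|z|\big)>-\infty .
\end{equation}
Among probability measures, the functional $\iint g(z-w)\,d\mu(z)\,d\mu(w)+\int V\,d\mu$ then has a unique minimizer $\mu_V$ \cite{ST}. We write $I_V$ for the minimum. The support $S_V$ of $\mu_V$ is compact and is called the droplet.

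Suppose that $\mu_V$ has a density $\rho_V$ on $S_V$. The free energy is known to order $N$:
\begin{equation}\label{expansion}
\frac1\beta\log Z_{N,V}=-N^2I_V+\frac12N\log N+N\zeta_\beta+\Big(\frac12-\frac1\beta\Big)N\int\log\rho_V\,d\mu_V+\cR_N(V),
\end{equation}
where $\zeta_\beta$ does not depend on $V$. For regular potentials, Theorem 1.1 of \cite{BBNY} gives $\cR_N(V)=O(N^{23/24+\eps})$, and Serfaty \cite{Ser} improved this to $O(N^{3/4}\log N)$. The next term is expected to be a surface tension, of order $N^{1/2}$ \cite{CFTW}. Our subject is the size of $\cR_N(V)$.

\subsection{Main results}

Besides \eqref{growth}, we make two assumptions.
\begin{itemize}
\item[(A1)] $V$ is $C^{1,1}$ near $S_V$, and $\partial S_V$ is a finite union of nonconstant rectifiable curves.
\item[(A2)] $\mu_V=\rho_V\one_{S_V}\,dz$, where $\rho_V:\C\to[\alpha_0,\alpha_0^{-1}]$ is a $C^{1,1}$ function with bounded first and second derivatives, and $0<\alpha_0\le\frac12$.
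\end{itemize}
Since $\rho_V=\Delta V/4\pi$ on the droplet, (A2) holds if $V$ is $C^{3,1}$ near $S_V$ and $\Delta V>0$ on $S_V$. These hypotheses are therefore weaker than those of \cite[Theorem 1.1]{BBNY}. The droplet may have several components, holes and cusps, and $V$ may be degenerate outside it.

\begin{theorem}\label{main}
For every $\beta>0$ there is a constant $\zeta_\beta$ with the following property. If $V$ satisfies \eqref{growth}, {\rm(A1)} and {\rm(A2)}, then as $N\to\infty$:
\begin{itemize}
\item[(i)] $\cR_N(V)=O(N^{3/5})$;
\item[(ii)] $\cR_N(V)=O(N^{1/2})$ if $\rho_V$ can be chosen so that $\log\rho_V$ is harmonic near $S_V$.
\end{itemize}
\end{theorem}

Part (ii) covers every admissible potential whose Laplacian is constant on the droplet, such as $|z|^2$ and its elliptic deformations. Its exponent is optimal at every temperature.

\begin{theorem}\label{sharp}
Let $V_0(z)=|z|^2$ and $V_1(z)=|z|^2+(|z|-1)_+^2$. Both satisfy the hypotheses of Theorem~\ref{main}(ii). For every $\beta>0$ there is $c>0$ such that, for all large $N$,
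\[
\cR_N(V_0)-\cR_N(V_1)\ge c\,N^{1/2}.
\]
\end{theorem}

Two questions remain open. We do not prove that $N^{-1/2}\cR_N(V)$ converges in case (ii), and we do not claim that the exponent $3/5$ in (i) is optimal. The hypothesis of (ii) says that the metric $\rho_V|dz|^2$ is flat, and curvature is the only source of the loss in (i). Heuristically, curvature would force of order $N^{1/2}$ dislocations in a solid phase, each at a logarithmic cost. So it is not clear that (ii) should hold for all $V$ and all $\beta$.

\subsection{Related results}

The expansion \eqref{expansion} with $\cR_N=o(N)$ is due to Lebl\'e and Serfaty \cite{LS17}. A power saving was the key to the central limit theorem of \cite{BBNY}; see also \cite{LS18}. Armstrong and Serfaty \cite{AS} obtained the error $O(\sqrt{N\log N})$ for a different model, a square with constant background and Neumann boundary conditions. For the confined gas, the best bound that we know of at general $\beta$ is $O(N^{3/4}\log N)$, from \cite[Theorem 2]{Ser}, where it is stated in terms of the thermal equilibrium measure. Its main error comes from a boundary layer in which local laws were not available, so it does not improve for quadratic $V$. The results of \cite{AS,Ser} also cover higher dimensions and temperatures depending on $N$, which ours do not.

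Further terms of the expansion were predicted in \cite{ZW,CFTW}. For $\beta=1$ much finer expansions have been proved for special potentials; see \cite{BKS,BYY} and the overview in \cite{SF}. For recent work on the fluid phase, which we do not use, see \cite{BL}.

Several of our tools adapt earlier ideas. Screening the interaction by a Yukawa mass is the strategy of \cite{BBNY}, and the comparison of subadditive and superadditive free energies is that of \cite{AS}. Maximum principles were applied to minimizers in \cite{RNS}, following Lieb, and to the Gibbs measure in \cite{Am,AR,Th}. Averaging over the translates of a cell goes back at least to \cite{GS}. Transport, and the use of free energy estimates to control its first variation, come from \cite{LS18,Ser}, and sharp bounds on the variations of the energy are proved in \cite{RS}. We obtain the bound that we need from Harnack's inequality along a holomorphic motion, a device familiar from \cite{Ast}.

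\subsection{Proof sketch}

We rescale so that the density is of order one, and add a Yukawa mass $w$ supported near a family of curves. Turning on the mass from $0$ to $1$ changes the free energy at the rate $\E\int h^2$, where $h$ is the electric potential and the integral is over a unit neighbourhood of the curves. When the mass is $t$, we show that $h$ is of size at most $\log(1/t)$ there. The bound comes from adding or deleting one particle and from a maximum principle, and it holds up to the edge. As $\log^2(1/t)$ is integrable, screening costs a constant per unit length. These estimates are stated in Section~\ref{s:prelim} and proved in Appendix~\ref{s:app}.

Once the curves are screened, the cells between them decouple by deterministic inequalities. In Section~\ref{s:domain} we deduce that the free energy is additive and conformally invariant, up to errors proportional to the perimeter. Cutting a curved domain into squares would lose a logarithm. We avoid this by covering a large square with overlapping translates of the domain.

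In Section~\ref{s:curved} the density varies on the scale $N^{1/2}$. On a cell of side $L$, a conformal map makes it constant up to an error $L^2/N$. A transport removes this error, at a cost that we show is effectively of second order, $L^2(L^2/N)^2$. This matches the perimeter for $L=N^{2/5}$, and the total error is $N/L=N^{3/5}$. Sections~\ref{s:main} and~\ref{s:sharp} complete the proofs of the two theorems.

\subsection{Notation}

We write $B_s(x)$ for a disk, $|E|$ for area, $\cH$ for length, and $E^{+s}=\{x:\dist(x,E)<s\}$. Absolutely continuous measures are identified with their densities. Constants $c,C>0$ may depend on $\beta$, on $V$, and on the parameter $K$ below. For a bounded open set $\Omega$, let
\[
\ell(\Omega)=1+\inf\{\cH(\Sigma):\ \Sigma\supset\partial\Omega\text{ compact and connected}\}.
\]
A \emph{domain} is a bounded open set, not necessarily connected, with $\ell(\Omega)<\infty$. Note that $\diam\Omega\le\ell(\Omega)$. We use the covering bounds $|E^{+s}|\le Cs^2|E^{+1}|$ for $s\ge1$, and $|\Sigma^{+s}|\le Cs(\cH(\Sigma)+s)$ for connected $\Sigma$.

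\section{Preliminaries}\label{s:prelim}

\subsection{Screened energy}

Let $w\ge0$ be bounded and compactly supported. For compactly supported $\tau\in L^2$, define
\begin{equation}\label{Q}
\cQ_w(\tau)=\sup_\varphi\Big\{2\int\varphi\tau-\frac1{2\pi}\int\big(|\nabla\varphi|^2+w\varphi^2\big)\Big\},
\end{equation}
where $\varphi\in H^1_{\rm loc}$ and $\nabla\varphi\in L^2$. A configuration is a measure $X=\sum_{i=1}^n\delta_{x_i}$ with distinct $x_i$, and $|X|=n$. Let $\eta_\eps$ be the uniform probability density on $B_\eps(0)$, and $c_\eps=(g*\eta_\eps*\eta_\eps)(0)$. The energy of $X$ in the background $\mu$ is
\begin{equation}\label{F}
F_w(X,\mu)=\lim_{\eps\to0}\big(\cQ_w(\eta_\eps*X-\mu)-nc_\eps\big).
\end{equation}
It is nonincreasing in $w$. For $w=0$ it equals $\iint_{x\ne y}g(x-y)\,d(X-\mu)^{\otimes2}$ if $n=\int\mu$, and $+\infty$ otherwise.

For $w\ne0$, let $G=G_w$ solve $(-\Delta+w)G(\cdot,y)=2\pi\delta_y$ and be bounded at infinity. This kernel is positive and symmetric, $\int wG(\cdot,y)=2\pi$, and $G(x,y)-g(x-y)$ is continuous. Let $R(x)$ be the value of this difference at $y=x$. Then $\cQ_w(\tau)=\iint G\,\tau\otimes\tau$. In terms of the \emph{potential} $h=G(X-\mu)$,
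\begin{gather}
F_w(X+\delta_x,\mu)-F_w(X,\mu)=2h(x)+R(x),\label{insert}\\
F_w(X,\mu)=\min_\sigma\Big\{F_0(X,\mu+\sigma)+2\pi\int\frac{\sigma^2}w\Big\},\qquad\text{with minimizer }\sigma=\frac{wh}{2\pi}.\label{min}
\end{gather}
Here $\sigma\in L^2$ vanishes where $w$ does. Formula \eqref{min}, and its analogue for $\cQ_w$, follow from the inequality $w\varphi^2/2\pi\ge2\varphi\sigma-2\pi\sigma^2/w$, which is an equality at $\sigma=w\varphi/2\pi$.

Next we separate the short-range repulsion. Fix $r_0\le\frac12$ and put
\[
\eta=\eta_{r_0},\qquad k_1=g-g*\eta,\qquad k=k_1+k_1*\eta .
\]
The functions $k_1$ and $k$ are nonnegative and vanish outside $B_{r_0}(0)$ and $B_{2r_0}(0)$, respectively. Let
\[
\sP(X)=\sum_{i\ne j}k(x_i-x_j),\qquad \sS(X)=\sP(X)-\sum_i\big(c_{r_0}+2k_1*\mu(x_i)\big).
\]
Substitute $\varphi=f+k_1*\eta_\eps*X$ in \eqref{Q}, use $-\Delta k_1=2\pi(\delta_0-\eta)$, and let $\eps\to0$. This gives
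\begin{equation}\label{smear}
F_w(X,\mu)=\sS(X)+\sup_f\Big\{2\int f\,(\eta*X-\mu)-\frac1{2\pi}\int|\nabla f|^2-\frac1{2\pi}\int w\,(f+k_1*X)^2\Big\}.
\end{equation}
There is an absolute constant $C_0$ such that
\begin{equation}\label{L2}
r_0^2\|\eta*X\|_2^2+r_0^{-2}\|k_1*X\|_2^2\le C_0\big(\sP(X)+|X|\big).
\end{equation}
Indeed, for a grid of squares $q$ of side $r_0/2$, the left side is at most $C\sum_qX(q)^2$, and $k\ge c$ on $B_{r_0}(0)$. Taking $f=0$ in \eqref{smear} and $r_0$ small, we obtain stability:
\begin{equation}\label{stab}
F_w(X,\mu)\ge-C_K|X|\qquad\text{if }0\le\mu,w\le K .
\end{equation}

\subsection{Ensembles}

A \emph{model} is a triple $M=(\mu,\lambda,w)$, where the activity $\lambda\ge0$ is integrable. Its partition function is
\[
\Xi(M)=\sum_{n\ge0}\frac1{n!}\int_{\C^n}e^{-\beta F_w(X,\mu)}\prod_{i=1}^n\lambda(x_i)\,dx_i ,
\]
and $\E=\E_M$ denotes the corresponding expectation. For $w=0$ only the neutral term survives, so the canonical ensemble is a special case. For $w\ne0$ we set
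\[
r(x)=r_w(x)=1+\cQ_w\big(\eta_1(\cdot-x)\big).
\]
This is roughly the logarithm of the screening length at $x$. If $w\ge t$ on a set $E\subset B_s(x)$ with $|E|\ge c$, then the choice $\sigma=\one_E/|E|$ in the analogue of \eqref{min} for $\cQ_w$ gives
\begin{equation}\label{rbound}
r(x)\le\frac{2\pi}{t|E|}+C\log(2+s).
\end{equation}

\subsection{Local estimates}

In this subsection $K\ge1$ is arbitrary, and $\Gamma\subset\Lambda$ are bounded Borel sets with
\begin{equation}\label{setting}
K^{-1}\one_\Lambda\le\lambda\le K\one_\Lambda,\qquad0\le\mu,w\le K\one_\Lambda,\qquad\partial\Lambda\subset\Gamma^{+K}.
\end{equation}
The choice $\Gamma=\Lambda$ is allowed. The two propositions below are proved in Appendix~\ref{s:app}.

\begin{proposition}[Local law]\label{local}
Assume \eqref{setting} and $w\ne0$. Then
\[
\E\Big[X(\Gamma)+\int_\Gamma h^2\Big]\le C\,|\Gamma^{+1}|\,\sup_\Gamma r^2 .
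\]
\end{proposition}

\begin{lemma}\label{cost}
Assume \eqref{setting}, and put $w_t=w+t\one_\Gamma$ and $\Xi_t=\Xi(\mu,\lambda,w_t)$. Let $0\le t_0\le1\le t_1$ with $w_{t_0}\ne0$. If $r_{w_t}\le K\log(2+1/t)$ on $\Gamma$ for $t_0<t\le1$, then
\[
0\le\log\Xi_{t_1}-\log\Xi_{t_0}\le C_{K,t_1}|\Gamma^{+1}| .
\]
\end{lemma}

\begin{proof}
Let $0<t\le t'\le2t$, and let $h$ be the potential for $w_{t'}$. The choice $\sigma=w_{t'}h/2\pi$ in \eqref{min} gives $F_{w_t}-F_{w_{t'}}\le\frac t\pi\int_\Gamma h^2$. By Jensen's inequality and Proposition~\ref{local},
\[
0\le\log\Xi_{t'}-\log\Xi_t\le Ct\log^2(2+1/t)\,|\Gamma^{+1}|\qquad(t_0\le t\le t'\le t_1).
\]
Now sum over dyadic $t$. If $t_0=0$, then $\Xi_t\to\Xi_0$ as $t\downarrow0$, by dominated convergence and \eqref{stab}.
\end{proof}

\begin{proposition}[Canonical ensemble]\label{canon}
Assume \eqref{setting}, $\int\mu=N\in\mathbb N$, $\diam\Lambda\le K\sqrt N$ and $|\Gamma^{+1}|\le K\sqrt N$. Suppose that $|\Gamma\cap B_s(x)|\ge s/K$ for $x\in\Gamma$ and $1\le s\le\sqrt N$. Then, for large $N$,
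\[
\log\Xi(\mu,\lambda,0)\ge\log\Xi(\mu,\lambda,\one_\Gamma)-C\sqrt N .
\]
\end{proposition}

\section{Free energy of a domain}\label{s:domain}

\subsection{Main results}

Fix $K\ge10$, so large that all backgrounds $\rho$ and activities $\lambda$ used below take values in $[K^{-1},K]$. Fix $r_0\le\frac12$ with $KC_0r_0^2\le1$, and put $A=2\pi C_0r_0^{-2}$. By \eqref{L2},
\begin{equation}\label{absorb}
\frac K{2\pi}\|k_1*X\|_2^2\le\sP(X)+|X|,\qquad\frac{2\pi}A\|\eta*X\|_2^2\le\sP(X)+|X| .
\end{equation}

A \emph{realization} of $(\Omega,\rho,\lambda)$, where $\Omega$ is a domain, is a model $(\rho\one_\Omega,\lambda\one_\Lambda,w)$ such that, for some Borel set $\Gamma$,
\[
(\partial\Omega)^{+1/K}\subset\Gamma\subset(\partial\Omega)^{+K},\qquad\Lambda=\Omega\cup\Gamma,\qquad K^{-1}\one_\Gamma\le w\le K\one_\Gamma .
\]
The \emph{standard} realization has $\Gamma=(\partial\Omega)^{+1}$ and $w=\one_\Gamma$.

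We compare realizations with a Dirichlet model. Let
\[
\Omega^{(s)}=\{x\in\Omega:\dist(x,\partial\Omega)>K+s\},\qquad W(\Omega)=\Omega^{(3)}\setminus\Omega^{(7)} .
\]
For $X$ supported in $\Omega^{(6)}$, define $F^\Omega(X)$ by \eqref{Q}--\eqref{F} with $\mu=\rho\one_\Omega$ and $w=A\one_{W(\Omega)}$, but with $\varphi$ restricted to $H^1_0(\Omega^{(3)})$. Formula \eqref{smear} holds for $F^\Omega$, with $f\in H^1_0(\Omega^{(3)})$. Put
\[
\Phi(\Omega,\rho,\lambda)=\log\sum_{n\ge0}\frac1{n!}\int_{(\Omega^{(6)})^n}e^{-\beta F^\Omega(X)}\prod_i\lambda(x_i)\,dx_i .
\]
This depends only on $\rho|_\Omega$ and $\lambda|_{\Omega^{(6)}}$, and it vanishes if $\Omega^{(3)}$ is empty. We write $\Phi(\Omega)$ when $\rho$ and $\lambda$ are understood, and $\Phi(\Omega,\rho)=\Phi(\Omega,\rho,\rho^{1-\beta/2})$.

\begin{theorem}[Additivity]\label{add}
Let $\Omega_\alpha$ be finitely many disjoint open subsets of a domain $\Omega$. Let $\Sigma$ be a compact connected set of finite length that contains $\partial\Omega$ and $\Omega\setminus\bigcup\Omega_\alpha$. Then every realization $M$ of $(\Omega,\rho,\lambda)$ satisfies
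\[
\Big|\log\Xi(M)-\sum_\alpha\Phi(\Omega_\alpha)\Big|\le C\big(1+\cH(\Sigma)\big).
\]
In particular, $\log\Xi(M)=\Phi(\Omega)+O(\ell(\Omega))$.
\end{theorem}

\begin{theorem}[Constant density]\label{flat}
There is a constant $\ff$, depending only on $\beta$, such that $|\Phi(\Omega,1)-\ff\,|\Omega||\le C\ell(\Omega)$ for every domain $\Omega$.
\end{theorem}

\subsection{Upper bound}

We allow overlapping cells and an additional test function.

\begin{lemma}\label{upper}
Let $\Omega_\alpha$ be finitely many domains, with weights $\theta_\alpha>0$ such that $\sum\theta_\alpha\one_{\Omega_\alpha}\le1$. Let $(\mu,\lambda',w)$ be a model with $0\le\mu,w\le K$. Suppose that $\mu=\rho$ on $\Omega_\alpha$, $w=0$ on $\Omega_\alpha^{(0)}$, and $\lambda'=\lambda$ on $\Omega_\alpha^{(6)}$, for every $\alpha$. Let $\varphi$ be Lipschitz, constant near infinity, and zero on $\bigcup\Omega_\alpha\cup\{w>0\}$. Then, with $\theta=\sum\theta_\alpha\one_{\Omega_\alpha^{(6)}}$,
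\[
\log\Xi\big(\mu,\lambda'e^{2\beta\eta*\varphi},w\big)\le\sum_\alpha\theta_\alpha\Phi(\Omega_\alpha)+C\int(1-\theta)\lambda'+2\beta\int\varphi\mu+\frac\beta{2\pi}\int|\nabla\varphi|^2 .
\]
\end{lemma}

\begin{proof}
Let $X_\alpha$ and $X'_\alpha$ be the restrictions of $X$ to $\Omega_\alpha^{(1)}$ and $\Omega_\alpha^{(6)}$, and $X''_\alpha=X_\alpha-X'_\alpha$. Let $Y$ consist of the particles that lie in no $\Omega_\alpha^{(1)}$. Let $f_\alpha$ be the maximizer in \eqref{smear} for $F^{\Omega_\alpha}(X'_\alpha)$, and use $f=\varphi+\sum\theta_\alpha f_\alpha$ in \eqref{smear} for $F_w(X,\mu)$.

By the Cauchy--Schwarz inequality, $|\nabla f|^2\le|\nabla\varphi|^2+\sum\theta_\alpha|\nabla f_\alpha|^2$. On $\{w>0\}$ we have $f=0$ and $k_1*X=k_1*Y$, so by \eqref{absorb} the last integral in \eqref{smear} contributes at least $-\sP(Y)-|Y|$. Since $k\ge0$,
\[
\sS(X)\ge\sum_\alpha\theta_\alpha\sS(X_\alpha)+\sP(Y)-C\sum_i\Big(1-\sum_\alpha\theta_\alpha\one_{\Omega_\alpha^{(1)}}(x_i)\Big).
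\]
Moreover $\int f_\alpha\,\eta*X=\int f_\alpha\,\eta*X_\alpha$.

It remains to remove $X''_\alpha$. The function $\varphi_\alpha=f_\alpha+k_1*X'_\alpha$ vanishes outside $\Omega_\alpha^{(3)}$, and $\eta*X''_\alpha$ vanishes on $\Omega_\alpha^{(7)}$. Using $k\ge k_1*\eta$ for the pairs between $X'_\alpha$ and $X''_\alpha$, and then \eqref{absorb}, we get
\begin{align*}
\sS(X_\alpha)+2\int f_\alpha\,\eta*X''_\alpha
&\ge\sS(X'_\alpha)+\sP(X''_\alpha)+2\int\varphi_\alpha\,\eta*X''_\alpha-C|X''_\alpha|\\
&\ge\sS(X'_\alpha)-\frac A{2\pi}\int_{W(\Omega_\alpha)}\varphi_\alpha^2-C|X''_\alpha| .
\end{align*}
Together these bounds give
\begin{equation}\label{pointwise}
F_w(X,\mu)\ge\sum_\alpha\theta_\alpha F^{\Omega_\alpha}(X'_\alpha)-C\sum_i(1-\theta(x_i))+2\int\varphi\,(\eta*X-\mu)-\frac1{2\pi}\int|\nabla\varphi|^2 .
\end{equation}

We integrate with Finner's inequality \cite{Fin}. It states that if $\nu=\bigotimes_j\nu_j$ is a finite product of finite measures, if $u_\gamma\ge0$ depends only on the coordinates in $I_\gamma$, and if $\sum_{\gamma:j\in I_\gamma}\theta_\gamma=1$ for every $j$, then
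\[
\int\prod_\gamma u_\gamma^{\theta_\gamma}\,d\nu\le\prod_\gamma\Big(\int u_\gamma\,d\nu_{I_\gamma}\Big)^{\theta_\gamma}.
\]
The measure $\sum_n\frac1{n!}(\lambda')^{\otimes n}$ on configurations is a product over the atoms $P$ of the partition generated by the sets $\Omega_\alpha^{(6)}$. Take the functions $e^{-\beta F^{\Omega_\alpha}(X'_\alpha)}$ with weights $\theta_\alpha$, and the functions $e^{\beta CX(P)}$ with weights $1-\theta|_P$. The latter have integrals $\exp(e^{\beta C}\int_P\lambda')$. The claim now follows from \eqref{pointwise}.
\end{proof}

\subsection{Lower bound: proof of Theorem~\ref{add}}

\begin{lemma}\label{seam}
Let $M$ be a realization of a domain $\Omega$, and let $\Sigma\supset\partial\Omega$ be compact and connected. Let $s\ge K$, $A'\ge1$ and $\Gamma'=\Lambda\cap\Sigma^{+s}$. Adding $A'\one_{\Gamma'}$ to $w$ increases $\log\Xi$ by at most $C_{s,A'}(1+\cH(\Sigma))$.
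\end{lemma}

\begin{proof}
Let $x\in\Gamma'$, $t\le1$ and $b=4s/t$. If $B_b(x)$ meets $\partial\Omega$, then $w\ge1/K$ on a disk of radius $1/K$ inside $B_{b+1}(x)$. Otherwise $B_b(x)\subset\Omega$, and $\Sigma$ joins $B_s(x)$ to the complement of $B_b(x)$, so $|\Gamma'\cap B_b(x)|\ge cb$. In both cases \eqref{rbound} gives $r_{w+t\one_{\Gamma'}}(x)\le C\log(2+1/t)$. Apply Lemma~\ref{cost}, with a larger value of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{add}]
Note that $\partial\Omega_\alpha\subset\Sigma$. Hence the set $\Gamma'=\Lambda\cap\Sigma^{+(K+8)}$ contains $\Lambda\setminus\bigcup\Omega_\alpha^{(7)}$, and $|\Gamma'|\le C(1+\cH(\Sigma))$. The upper bound is Lemma~\ref{upper} with $\theta_\alpha=1$ and $\varphi=0$.

For the lower bound, choose smooth $0\le\chi_\alpha\le1$ that equal $1$ on $\Omega_\alpha^{(5)}$, vanish outside $\Omega_\alpha^{(4)}$, and satisfy $|\Delta\chi_\alpha|\le C$. Let $X$ be supported in $\bigcup\Omega_\alpha^{(6)}$, and let $\tau=\eta_\eps*X-\rho\one_\Omega$ with $\eps<1$. For $\varphi\in H^1(\Omega)$ put $\varphi_\alpha=\chi_\alpha\varphi$. Then
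\begin{gather*}
\sum_\alpha\int|\nabla\varphi_\alpha|^2=\sum_\alpha\int\big(\chi_\alpha^2|\nabla\varphi|^2-\chi_\alpha\Delta\chi_\alpha\,\varphi^2\big)\le\int_\Omega|\nabla\varphi|^2+C\int_{\Omega\cap\Gamma'}\varphi^2,\\
2\int_\Omega\Big(\varphi-\sum_\alpha\varphi_\alpha\Big)\tau=-2\int_\Omega\Big(1-\sum_\alpha\chi_\alpha\Big)\varphi\rho\le\int_{\Omega\cap\Gamma'}(\varphi^2+K^2).
\end{gather*}
So, for a sufficiently large constant $A'$,
\begin{multline}\label{glue}
2\int_\Omega\varphi\tau-\frac1{2\pi}\int_\Omega\big(|\nabla\varphi|^2+A'\one_{\Gamma'}\varphi^2\big)\\
\le\sum_\alpha\Big\{2\int\varphi_\alpha\tau-\frac1{2\pi}\int\big(|\nabla\varphi_\alpha|^2+A\one_{W(\Omega_\alpha)}\varphi_\alpha^2\big)\Big\}+C|\Gamma'| .
\end{multline}
Taking suprema and letting $\eps\to0$, we find
\[
F_{w+A'\one_{\Gamma'}}(X,\rho\one_\Omega)\le\sum_\alpha F^{\Omega_\alpha}(X|_{\Omega_\alpha})+C|\Gamma'| .
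\]
Restrict the partition function with screening $w+A'\one_{\Gamma'}$ to such $X$. Its logarithm is at least $\sum\Phi(\Omega_\alpha)-C|\Gamma'|$. Lemma~\ref{seam} removes the added screening.
\end{proof}

\subsection{Consequences of additivity}

\begin{corollary}\label{apriori}
Let $M$ be a realization of $(\Omega,\rho,\lambda)$.
\begin{itemize}
\item[(a)] We have $|\Phi(\Omega)|+\E_M\big[\,|F_w|+|X|\,\big]\le C(|\Omega|+\ell(\Omega))$.
\item[(b)] Suppose that $\Omega$ lies in a square of side $D$, divided into open squares $q$ of side $L\ge1$. Then
\[
\Big|\Phi(\Omega)-\sum_q\Phi(\Omega\cap q)\Big|+\sum_q\ell(\Omega\cap q)\le C\big(\ell(\Omega)+D^2/L\big).
\]
\end{itemize}
\end{corollary}

\begin{proof}
Choose a compact connected $\Sigma\supset\partial\Omega$ with $\cH(\Sigma)\le\ell(\Omega)$.

(a) Add to $\Sigma$ the boundaries of the closed unit lattice squares that meet $\Omega$, and one short segment if $\Sigma$ lies inside a single square. The result is connected, and its length is $O(|\Omega|+\ell(\Omega))$. All the resulting cells have $\Phi=0$, so Theorem~\ref{add} bounds $|\log\Xi(M)|$ and $|\Phi(\Omega)|$. Next, $\tilde F=F_w+C_K|X|$ is nonnegative by \eqref{stab}. By Jensen's inequality,
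\[
\E_M\big[\tfrac\beta2\tilde F+|X|\big]\le\log\E_Me^{\frac\beta2\tilde F+|X|}\le C|\Lambda|-\log\Xi(M).
\]

(b) Add to $\Sigma$ the grid and a connecting segment, and apply Theorem~\ref{add}. For the new $\Sigma$, the set $(\Sigma\cap q)\cup\partial q$ contains $\partial(\Omega\cap q)$. It is connected, being the image of $\Sigma$ under the nearest point projection onto $\bar q$.
\end{proof}

The activity $\rho^{1-\beta/2}$ is the one that makes $\Phi$ conformally invariant.

\begin{lemma}\label{conformal}
Let $\phi$ be a bi-Lipschitz homeomorphism of $\C$ that is holomorphic on $\Omega$, and suppose that $\tilde\rho\circ\phi=\rho|\phi'|^{-2}$ on $\Omega$. Then
\[
|\Phi(\phi\Omega,\tilde\rho)-\Phi(\Omega,\rho)|\le C\ell(\Omega),
\]
where $C$ depends also on the bi-Lipschitz constant.
\end{lemma}

\begin{proof}
Take $\Sigma$ as in the last proof, and use \eqref{glue} with the single cell $\Omega$. Start from the standard realization of $(\phi\Omega,\tilde\rho,\tilde\rho^{1-\beta/2})$. Add screening near $\phi(\Sigma)$ as in Lemma~\ref{seam}, so that the resulting $\tilde w$ satisfies $|\phi'|^2\,\tilde w\circ\phi\ge A'$ on $\Omega\cap\Gamma'$. The new model $\tilde M$ has $\log\Xi(\tilde M)\le\Phi(\phi\Omega,\tilde\rho)+C\ell(\Omega)$.

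Apply \eqref{glue} to $\varphi=\tilde\varphi\circ\phi$, where $\tilde\varphi$ is any test function for $\cQ_{\tilde w}(\phi_*\tau)$. The Dirichlet integral over $\Omega$ is conformally invariant. The image of $\eta_\eps(\cdot-x_i)$ has logarithmic energy $c_\eps-\log|\phi'(x_i)|+o(1)$. Hence, for $X$ supported in $\Omega^{(6)}$,
\[
F_{\tilde w}(\phi_*X,\tilde\rho\one_{\phi\Omega})\le F^\Omega(X)+\sum_i\log|\phi'(x_i)|+C\ell(\Omega).
\]
Since $(\tilde\rho\circ\phi)^{1-\beta/2}|\phi'|^2=\rho^{1-\beta/2}|\phi'|^\beta$, a change of variables gives $\log\Xi(\tilde M)\ge\Phi(\Omega,\rho)-C\ell(\Omega)$. The opposite inequality follows by using $\phi^{-1}$.
\end{proof}

\subsection{Existence of the specific free energy: proof of Theorem~\ref{flat}}

Here $\rho=\lambda=1$. Let $Q_n=(0,n)^2$ and $\ff=\limsup_n\Phi(Q_n)/n^2$. This is finite by Corollary~\ref{apriori}(a). It does not depend on $K$, since by Theorem~\ref{add} it can be computed from standard realizations.

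Let $\Omega\neq\emptyset$, and let $m$ be the number of half-open unit lattice squares that meet $\Omega$. Both $m$ and $|\Omega^{(6)}|$ equal $|\Omega|+O(\ell(\Omega))$. There are $n^2+O_\Omega(n)$ translates of $\Omega$ by $\mathbb Z^2$ inside $Q_n$, and no point lies in more than $m$ of them. Apply Lemma~\ref{upper} to the standard realization of $Q_n$, with these translates and weights $1/m$. Dividing by $n^2$ and letting $n\to\infty$ gives
\[
\ff\le\frac{\Phi(\Omega)}m+C\Big(1-\frac{|\Omega^{(6)}|}m\Big).
\]
Thus, for every domain,
\begin{equation}\label{flatlower}
\Phi(\Omega)\ge\ff\,|\Omega|-C\ell(\Omega).
\end{equation}

For squares, Corollary~\ref{apriori}(b) gives $\Phi(Q_{jn})\ge j^2(\Phi(Q_n)-Cn)$. Letting $j\to\infty$, we get $\Phi(Q_n)\le\ff n^2+Cn$. Finally, translate $\Omega$ so that $\bar\Omega\subset Q_n$ with $n\le C\ell(\Omega)$. By Theorem~\ref{add}, and by \eqref{flatlower} for $Q_n\setminus\bar\Omega$,
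\[
\Phi(\Omega)\le\Phi(Q_n)-\Phi(Q_n\setminus\bar\Omega)+C\ell(\Omega)\le\ff\,|\Omega|+C\ell(\Omega).\qquad\qed
\]

\section{Slowly varying background}\label{s:curved}

\subsection{Main result}

Let $\mathcal D(\kappa)$ be the class of $C^{1,1}$ functions $\rho:\C\to[\alpha_0,\alpha_0^{-1}]$ with $|\nabla\rho|\le\kappa$ and $|\nabla^2\rho|\le\kappa^2$. Put
\[
\Psi(\Omega,\rho)=\Phi(\Omega,\rho)-\ff\int_\Omega\rho .
\]

\begin{theorem}\label{curved}
For every $\kappa>0$, every $\rho\in\mathcal D(\kappa)$ and every domain $\Omega$ of diameter $D$,
\[
|\Psi(\Omega,\rho)|\le C\big(\ell(\Omega)+\kappa^{4/5}D^2\big).
\]
\end{theorem}

\subsection{Transport}

\begin{lemma}\label{transport}
Let $v:\C\to\C$ be $\eps$-Lipschitz, let $\phi_s={\rm id}+sv$, and let $\rho_s$ be the image of the measure $\rho$ under $\phi_s$. There is $p\in\mathbb R$ such that, for all real $|s|\le1/(4\eps)$,
\[
\Psi(\phi_s\Omega,\rho_s)\ge\Psi(\Omega,\rho)+ps-C\ell(\Omega)-Cs^2\eps^2|\Omega| .
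\]
\end{lemma}

\begin{proof}
Let $M=(\mu,\rho^{1-\beta/2}\one_\Lambda,w)$ be the standard realization. Given $X$, let $\sigma$ be the minimizer in \eqref{min}, and $\nu=X-\mu-\sigma$. For \emph{complex} $s$ with $|s|<1/(2\eps)$, define
\begin{align*}
\mathcal E(s)&=F_0\big(\phi_{s*}X,\phi_{s*}(\mu+\sigma)\big)+2\pi\int\frac{\sigma^2}w\\
&=F_w(X,\mu)-\iint_{x\ne y}\log\Big|1+s\,\frac{v(x)-v(y)}{x-y}\Big|\,d\nu(x)\,d\nu(y).
\end{align*}
This is a harmonic function of $s$. The integral $\int\sigma^2/w$ is unchanged when both $\sigma$ and $w$ are pushed forward as measures. The Jacobian $J_s$ of $\phi_s$ is at least $1/4$. So \eqref{min} and \eqref{stab} give
\[
\mathcal E(s)\ge F_{\phi_{s*}w}(\phi_{s*}X,\phi_{s*}\mu)\ge-C|X| .
\]
Harnack's inequality and the interior derivative estimates for $\mathcal E+C|X|\ge0$ yield, for real $|s|\le1/(4\eps)$,
\[
\mathcal E(s)\le F_w(X,\mu)+s\,a(X)+Cs^2\eps^2\big(|F_w|+|X|\big),\qquad|a(X)|\le C\eps\big(|F_w|+|X|\big).
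\]

The model $M_s=(\phi_{s*}\mu,\rho_s^{1-\beta/2}\one_{\phi_s\Lambda},\phi_{s*}w)$ is a realization of $\phi_s\Omega$. Its activity pulls back to $\rho^{1-\beta/2}J_s^{\beta/2}$, and $\log J_s=s\operatorname{div}v+O(s^2\eps^2)$. By Jensen's inequality,
\begin{align*}
\log\frac{\Xi(M_s)}{\Xi(M)}&\ge\beta\,\E_M\Big[F_w-\mathcal E(s)+\frac12\sum_i\log J_s(x_i)\Big]\\
&\ge ps-Cs^2\eps^2\,\E_M\big[|F_w|+|X|\big],
\end{align*}
where $p$ does not depend on $s$. Conclude with Theorem~\ref{add} and Corollary~\ref{apriori}(a), noting that $\phi_s$ preserves the total mass.
\end{proof}

\subsection{Proof of Theorem~\ref{curved}}

We do not estimate the first variation $p$ directly. It is eliminated by transporting in both directions.

Let $B(\kappa)\ge0$ be the least constant such that $\Psi(\Omega,\rho)\le B(\kappa)(\ell(\Omega)+\kappa^{4/5}D^2)$ for all domains and all $\rho\in\mathcal D(\kappa)$. Corollary~\ref{apriori}(a) gives $B(\kappa)\le C(1+\kappa^{-4/5})$. Let $a\ge4$ be a constant to be chosen; constants $C$ in this proof do not depend on $a$. By Corollary~\ref{apriori}(a), it suffices to consider $D\ge2$ and $\kappa\le\kappa_0(a)$, with $\kappa_0(a)$ small.

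\smallskip\noindent\emph{Step 1: cells.}
Divide a square of side $D$ containing $\Omega$ into squares $q$ of side $L=D/\lceil D\kappa^{4/5}\rceil\geq 1$. Then
\begin{equation}\label{Lchoice}
L\le\kappa^{-4/5},\qquad D^2/L\le D+\kappa^{4/5}D^2 .
\end{equation}
Put $\ell_q=\ell(\Omega\cap q)+L$. By Corollary~\ref{apriori}(b) and $D\le\ell(\Omega)$,
\begin{equation}\label{cellsum}
\Big|\Psi(\Omega,\rho)-\sum_q\Psi(\Omega\cap q,\rho)\Big|+\sum_q\ell_q\le C\big(\ell(\Omega)+\kappa^{4/5}D^2\big).
\end{equation}

\smallskip\noindent\emph{Step 2: conformal normalization.}
Fix $q$, centred at $0$. On the doubled square $2q$ let
\[
\phi(x)=\rho(0)^{1/2}\big(x+\tfrac12bx^2\big),\qquad b=\partial\log\rho(0),
\]
where $\partial$ is the complex derivative. Since $|b|L\le C\kappa^{1/5}$ is small, $\phi$ extends to a bi-Lipschitz map of $\C$. The function $(\rho|\phi'|^{-2})\circ\phi^{-1}$ has value $1$ and gradient $0$ at the origin, and its second derivatives are $O(\kappa^2)$. Using a cutoff at scale $L$, extend its restriction to $\phi(q)$ to a function $\tilde\rho$ on $\C$ that equals $1$ outside $\phi(2q)$ and satisfies
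\[
|\nabla^j(\tilde\rho-1)|\le C\kappa^2L^{2-j},\qquad j=0,1,2 .
\]
With $\tilde\Omega=\phi(\Omega\cap q)$, Lemma~\ref{conformal} gives $|\Psi(\Omega\cap q,\rho)-\Psi(\tilde\Omega,\tilde\rho)|\le C\ell_q$.

\smallskip\noindent\emph{Step 3: a path of densities.}
Let
\[
v(x_1+ix_2)=\int_0^{x_1}\big(\tilde\rho(u+ix_2)-1\big)\,du .
\]
Then $|\nabla v|\le\eps:=C\kappa^2L^2$ and $|\nabla^2v|\le C\kappa^2L$. We may assume that $a\eps$ is small. For real $|s|\le a$, the map $\phi_s={\rm id}+sv$ has Jacobian $1+s(\tilde\rho-1)$. It pushes $\tilde\rho$ forward to the density $\rho_s$ given by
\[
\rho_s\circ\phi_s=\frac{\tilde\rho}{1+s(\tilde\rho-1)} .
\]
In particular, $\rho_1=1$. The chain rule gives $\frac12\le\rho_s\le2$, $|\nabla\rho_s|\le Ca\kappa^2L$ and $|\nabla^2\rho_s|\le Ca\kappa^2$. Hence $\rho_s\in\mathcal D(C_1\sqrt a\,\kappa)$, for a constant $C_1\ge1$.

Put $\psi(s)=\Psi(\phi_s\tilde\Omega,\rho_s)$. The domain $\phi_s\tilde\Omega$ has diameter $O(L)$, and $\ell(\phi_s\tilde\Omega)\le C\ell_q$. By Theorem~\ref{flat}, the definition of $B$, and \eqref{Lchoice},
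\begin{equation}\label{psibounds}
|\psi(1)|\le C\ell_q,\qquad\psi(s)\le Ca^{2/5}B(C_1\sqrt a\,\kappa)\,\ell_q,\qquad\eps^2L^2\le C\kappa^4L^6\le CL .
\end{equation}

\smallskip\noindent\emph{Step 4: upper bound.}
Apply Lemma~\ref{transport} to $(\tilde\Omega,\tilde\rho)$ with $s=1$ and $s=-a$, and eliminate $p$:
\[
\psi(0)\le\frac{a\psi(1)+\psi(-a)}{a+1}+C\ell_q+Ca\eps^2L^2\le\big(Ca+Ca^{-3/5}B(C_1\sqrt a\,\kappa)\big)\ell_q .
\]
Summing over $q$ with \eqref{cellsum}, we obtain
\[
B(\kappa)\le Ca+Ca^{-3/5}B(C_1\sqrt a\,\kappa)\qquad\text{for }\kappa\le\kappa_0(a).
\]
Fix $a$ so that $Ca^{-3/5}\le\frac12$, and iterate until the argument of $B$ exceeds $\kappa_0(a)$. This shows that $\sup_\kappa B(\kappa)<\infty$.

\smallskip\noindent\emph{Step 5: lower bound.}
Apply Lemma~\ref{transport} to $(\phi_1\tilde\Omega,1)$, with the vector field $v\circ\phi_1^{-1}$ and $s=\pm1$. This gives $\psi(0)+\psi(2)\ge2\psi(1)-C\ell_q$. By \eqref{psibounds} and Step 4, $\psi(2)\le C\ell_q$, with $a$ now fixed. Therefore $\psi(0)\ge-C\ell_q$, and \eqref{cellsum} completes the proof. \qed

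\section{Proof of Theorem~\ref{main}: free energy of the confined gas}\label{s:main}

\subsection{Rescaling}

The Euler--Lagrange conditions \cite{ST} state that, for some constant $c_V$, the function $\xi_V=g*\mu_V+\frac12V-c_V$ is nonnegative quasi-everywhere and vanishes quasi-everywhere on $S_V$. Near $S_V$ it is continuous and has bounded Laplacian. Harnack's inequality therefore gives $0\le\xi_V\le C\dist(\cdot,S_V)^2$ there. By \eqref{growth}, $\xi_V(z)\ge c\log|z|$ for $|z|\ge C$. Put
\[
\Omega=\sqrt N\operatorname{int}S_V,\qquad\rho(x)=\rho_V(x/\sqrt N),\qquad\mu=\rho\one_\Omega,\qquad\lambda_V(x)=e^{-2\beta N\xi_V(x/\sqrt N)} .
\]
Then $\partial\Omega=\sqrt N\,\partial S_V$, $\ell(\Omega)\le C\sqrt N$ and $\int\mu=N$. Expanding the energy around $\mu_V$, with $x_j=\sqrt Nz_j$, gives
\[
H_{N,V}(\mathbf z)=N^2I_V-\tfrac12N\log N+2N\sum_j\xi_V(z_j)+F_0(X,\mu).
\]
By Stirling's formula,
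\begin{equation}\label{split}
\log Z_{N,V}=-\beta N^2I_V+\tfrac\beta2N\log N-N+\log\Xi(\mu,\lambda_V,0)+O(\log N).
\end{equation}

\subsection{Removing the edge}

We claim that
\begin{equation}\label{edge}
\log\Xi(\mu,\lambda_V,0)=\Phi(\Omega,\rho,1)+O(\sqrt N).
\end{equation}

Let $\Gamma=(\partial\Omega)^{+1}$ and $\Lambda=\Omega\cup\Gamma$. We have $c\le\lambda_V\le1$ on $\Lambda$, and $\lambda_V=1$ on $\Omega$. Every point of $\partial\Omega$ lies on a curve in $\partial\Omega$ of diameter at least $c\sqrt N$, so Proposition~\ref{canon} applies. Together with Theorem~\ref{add}, it gives
\[
\Xi(\mu,\lambda_V,0)\ge\Xi(\mu,\lambda_V\one_\Lambda,0)\ge e^{-C\sqrt N}\,\Xi(\mu,\lambda_V\one_\Lambda,\one_\Gamma)\ge e^{\Phi(\Omega,\rho,1)-C\sqrt N}.
\]

For the upper bound, apply Lemma~\ref{upper} with the single cell $\Omega$, with $w=0$, and with
\[
\varphi=\frac3{2\beta}\log\big(1+\min\{\dist(\cdot,\Omega),\sqrt N\}\big),\qquad\lambda'=\lambda_Ve^{-2\beta\eta*\varphi}.
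\]
Since $|(\partial\Omega)^{+s}|\le Cs\sqrt N$ for $1\le s\le\sqrt N$, we have $\int|\nabla\varphi|^2\le C\sqrt N$. The same bound shows that the points outside $\Omega^{(6)}$ and within distance $\sqrt N$ of $\Omega$ contribute $O(\sqrt N)$ to $\int\lambda'$. The remaining points outside $\Omega$ contribute $O(1)$. Indeed, $\lambda'\le CN^{-3/2}$ there, and $\lambda'\le|x/\sqrt N|^{-cN}$ for $|x|\ge C\sqrt N$. This proves \eqref{edge}.

\subsection{Changing the activity}

Let $\psi=(1-\beta/2)\log\rho$. We claim that
\begin{equation}\label{tilt}
\Phi(\Omega,\rho)=\Phi(\Omega,\rho,1)+\int\psi\mu+O(\sqrt N).
\end{equation}
Take a cutoff $\chi$ with bounded derivatives that equals $1$ on $\Omega^{(5)}$ and vanishes outside $\Omega^{(4)}$. Then $\Phi(\Omega,\rho)=\Phi(\Omega,\rho,e^{\chi\psi})$. Compare the standard realizations with activities $1$ and $e^{\chi\psi}$, by Jensen's inequality in both directions. It suffices to show that
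\[
\E\Big|\int\chi\psi\,d(X-\mu)\Big|\le C\sqrt N
\]
in each of them. The integral equals $-\frac1{2\pi}\int h\,\Delta(\chi\psi)$, and
\[
|\Delta(\chi\psi)|\le C\one_{\Gamma'}+CN^{-1}\one_\Lambda,\qquad\Gamma'=\Lambda\cap(\partial\Omega)^{+(K+8)} .
\]
By \eqref{rbound}, $r\le C$ on $\Gamma'$ and $r\le C\log N$ on $\Lambda$. Proposition~\ref{local}, applied to $\Gamma'$ and to $\Lambda$, gives $\E\int_{\Gamma'}|h|\le C\sqrt N$ and $\E\int_\Lambda|h|\le CN\log N$. This proves \eqref{tilt}.

\subsection{Conclusion}

Set $\zeta_\beta=(\ff-1)/\beta$. Combining \eqref{split}, \eqref{edge} and \eqref{tilt}, we find
\[
\beta\,\cR_N(V)=\Psi(\Omega,\rho)+O(\sqrt N).
\]
Since $\rho\in\mathcal D(C/\sqrt N)$ and $\diam\Omega\le C\sqrt N$, Theorem~\ref{curved} gives $\Psi(\Omega,\rho)=O(N^{3/5})$. This is (i).

For (ii), use Corollary~\ref{apriori}(b) to cut $\Omega$ with $O(1)$ squares of side at most $\delta\sqrt N$, where $\delta>0$ is small and fixed. On each square $q$ that meets $\Omega$, the function $\log\rho$ is harmonic, so $\rho=|\phi'|^2$ for a holomorphic $\phi$. If $x_q$ is the centre of $q$, then $\phi(x)-\phi'(x_q)x$ is $C\delta$-Lipschitz on $q$. Extending this difference to $\C$ makes $\phi$ a bi-Lipschitz map of the plane. By Lemma~\ref{conformal} and Theorem~\ref{flat},
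\[
\Psi(\Omega\cap q,\rho)=\Psi\big(\phi(\Omega\cap q),1\big)+O(\sqrt N)=O(\sqrt N).
\]
Summing over $q$ proves (ii). \qed

\section{Proof of Theorem~\ref{sharp}: optimality}\label{s:sharp}

The potentials $V_0\le V_1$ agree on the unit disk. So both have the uniform measure on this disk as equilibrium measure, and $I_{V_0}=I_{V_1}$. Use the notation of Section~\ref{s:main} for $V=V_1$, so that $\Omega=B_{\sqrt N}(0)$ and $\rho=1/\pi$. Let $p$ be the one-point density of $X$, which is radial. By Jensen's inequality,
\[
\cR_N(V_0)-\cR_N(V_1)=\frac1\beta\log\frac{Z_{N,V_0}}{Z_{N,V_1}}\ge\int\big(|x|-\sqrt N\big)_+^2\,p(x)\,dx .
\]
It suffices to show that $p\ge c$ for $\sqrt N+1\le|x|\le\sqrt N+2$.

Let $L$ be a large constant and $\Omega'=B_{\sqrt N-5L}(0)$. In this paragraph, constants do not depend on $L$. Theorem~\ref{add} and Corollary~\ref{apriori}(a) give
\[
\Phi(\Omega',\rho,1)\le\Phi(\Omega,\rho,1)+CL\sqrt N .
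\]
Also $\int_{\C\setminus\Omega}\lambda_V\le C\sqrt N$, because $\xi_V\ge\frac12(|z|-1)_+^2$. Let $\chi(x)=\chi_0((\sqrt N-|x|)/L)$, where $\chi_0\ge0$ is a fixed nonzero smooth function supported in $(1,2)$ or in $(3,4)$. Apply Lemma~\ref{upper} with the cell $\Omega'$, with $\lambda'=\lambda_V$, and with $\varphi=\pm L\chi$. Dividing by $\Xi(\mu,\lambda_V,0)$ and using \eqref{edge}, we get
\[
\log\E\exp\Big(\pm2\beta L\int\chi\,(\eta*X-\mu)\Big)\le CL\sqrt N .
\]
By Jensen's inequality, $|\int(\eta*\chi)\,p-\frac1\pi\int\chi|\le C\sqrt N$, whereas $\int\chi\ge cL\sqrt N$. So we can fix $L$ such that, for both choices of $\chi_0$, the average of $p$ with weight $\eta*\chi$ lies in $[\frac1{2\pi},\frac2\pi]$. Hence there are radii $s_1,s_2$ with
\begin{equation}\label{tworadii}
\sqrt N-5L\le s_1\le s_2-1\le\sqrt N-1,\qquad p(s_1)\le\tfrac2\pi,\qquad p(s_2)\ge\tfrac1{2\pi}.
\end{equation}

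The function $p(x)e^{\beta NV_1(x/\sqrt N)}$ is an integral of the functions $\prod_{j\ge2}|x-x_j|^{2\beta}$ against a positive measure. Its logarithm is therefore subharmonic; this observation is also used in \cite{Th}. Being radial, the logarithm is a convex function of $y=\sqrt N\log(|x|/\sqrt N)$. For $|y|\le\sqrt N$, the second derivative of $NV_1(e^{y/\sqrt N})$ is bounded. Thus $\log p+Cy^2$ is convex in $y$ on this range. Together with \eqref{tworadii}, this gives $p\ge c$ for $\sqrt N+1\le|x|\le\sqrt N+2$. \qed

\appendix

\section{Local law for the screened gas}\label{s:app}

Throughout this appendix \eqref{setting} holds and $w\ne0$. We write $\eta_x=\eta_1(\cdot-x)$.

\subsection{Preliminary bounds}

Since $\cQ_w^{1/2}$ is a norm and $\cQ_w\le\cQ_0$,
\begin{equation}\label{rlip}
r(y)\le2r(x)+C\log(2+|x-y|).
\end{equation}
The functions $G(\cdot,x)-g(\cdot-x)$ and $G\eta_x-g*\eta_x$ are subharmonic, because $G\ge0$. The mean value inequality gives
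\[
R(x)\le G\eta_x(x),\qquad G\eta_x(y)\le\int\eta_y\,G\eta_x+C\le\sqrt{r(x)r(y)}+C .
\]
Therefore
\begin{equation}\label{Rbound}
R(x)\le r(x)+C,\qquad G\eta_x\le Cr(x)\ \text{ on }B_1(x).
\end{equation}

Let $p$ be the one-point density. Its integral $\E|X|$ is finite by \eqref{stab}. For each particle put
\[
e_i=F_w(X,\mu)-F_w(X-\delta_{x_i},\mu),\qquad H_i=\lim_{y\to x_i}\big(h(y)+\log|y-x_i|\big).
\]
By \eqref{insert}, $H_i=\frac12(e_i+R(x_i))$. The definition of the Gibbs measure and \eqref{insert} also give, for every $\omega\ge0$,
\begin{equation}\label{gnz}
p(x)=\lambda(x)\,\E e^{-\beta(2h(x)+R(x))},\qquad\E\sum_i\omega(x_i)e^{\beta e_i}=\int\omega\lambda .
\end{equation}
The first identity bounds $h$ from below. The second bounds $h$ from above at the particles, and the next lemma extends that bound to the plane.

\subsection{A maximum principle}

We use Beurling's projection estimate for Green functions, which follows from \cite[Theorem 5]{Bae}. Let $0<\eps\le\frac14$, and let $U\ni0$ be a connected open set that omits a point of each circle $|y|=s$ with $\eps\le s\le1$. Then its Green function satisfies $G_U(y,0)\le G_{\C\setminus[-1,-\eps]}(|y|,0)$. Computing the right side, we get
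\begin{equation}\label{beurling}
G_U(y,0)\le2\operatorname{arsinh}\sqrt{\frac{\eps(1+|y|)}{(1-\eps)|y|}}\le C\sqrt\eps\,\big(1+|y|^{-1/2}\big).
\end{equation}

\begin{lemma}\label{maxp}
There is $C_2=C_2(K)$ with the following property. Suppose that $w\le t\le K$, and let $0<\eps_i\le\frac14$. Let $b\ge0$ be continuous, with $(-\Delta+w)b\ge0$ and
\[
b\ge e^{t/4}(H_i)_++\log(1/\eps_i)+C_2\quad\text{on }\bar B_1(x_i),\text{ for every }i .
\]
Then $h(y)\le b(y)+C\sum_i\sqrt{\eps_i}\,(1+|y-x_i|^{-1/2})$ for all $y$.
\end{lemma}

\begin{proof}
If $X$ is empty, then $h\le0$. Otherwise fix $i$, and translate so that $x_i=0$. In the unit disk, $u=h+\log|\cdot|$ satisfies
\[
(-\Delta+w)u\ge-2\pi\mu+w\log|y|\ge-C/|y| .
\]
Let $s\le1$, and suppose that $m=\min_{|y|=s}u$ is positive. The function $me^{t(|y|^2-s^2)/4}-C(1-|y|)$ satisfies the opposite differential inequality, and it is at most $u$ on $|y|=s$. Comparing the two at the origin gives $m\le e^{t/4}((H_i)_++C)$. Hence, for $C_2$ large, each circle about $x_i$ of radius $s\in[\eps_i,1]$ contains a point where $h\le b$.

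The set $\{h>b\}$ is thus open with nonpolar complement. On each of its components $U$,
\[
-\Delta(h-b)\le2\pi X-w(h-b)\le2\pi X .
\]
So $h-b-\sum_{x_i\in U}G_U(\cdot,x_i)$ is subharmonic and bounded above in $U$, and its upper limit at each finite boundary point is nonpositive. By the extended maximum principle it is nonpositive. Now apply \eqref{beurling}.
\end{proof}

\subsection{Proof of Proposition~\ref{local}}

\noindent\emph{Step 1: lower bound on $h$.}
By \eqref{gnz} and \eqref{Rbound}, $\E e^{-2\beta h(x)}\le Cp(x)e^{\beta r(x)}$ for $x\in\Lambda$. Since $\log^2(e+\cdot)$ is concave on $[0,\infty)$,
\begin{equation}\label{hminus}
\E\,h_-(x)^2\le Cr(x)^2+C\log^2(2+p(x)),\qquad x\in\Lambda .
\end{equation}

\smallskip\noindent\emph{Step 2: upper bound on $h$.}
Fix $x\in\C$, let $\omega(y)=(1+|y|)^{-6}$, and put
\[
T=2+\sum_i\omega(x_i-x)\big(1+e^{\beta e_i}\big),\qquad\eps_i=\big(\omega(x_i-x)/T\big)^2 .
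\]
Then $\sum\sqrt{\eps_i}\le1$, and $\E T\le C+\omega*p(x)$ by \eqref{gnz}. We have $\beta e_i\le\log(T/\omega(x_i-x))$. So \eqref{rlip} and \eqref{Rbound} give
\[
(H_i)_++\log(1/\eps_i)\le C\big(r(x)+\log T+\log(2+|x_i-x|)\big).
\]
The function $b_x=G\eta_x-g*\eta_x+2$ satisfies
\[
(-\Delta+w)b_x=w(2-g*\eta_x)\ge0,\qquad b_x\ge\log(2+|\cdot-x|),
\]
and $b_x\le Cr(x)$ on $B_1(x)$. Lemma~\ref{maxp} therefore applies with $b=C(r(x)+\log T+b_x)$. As $|y|^{-1/2}$ is locally square integrable, it gives $\|h_+\|_{L^2(B_1(x))}\le C(r(x)+\log T)$. Thus
\begin{equation}\label{hplus}
\E\int_{B_1(x)}h_+^2\le Cr(x)^2+C\log^2\big(2+\omega*p(x)\big).
\end{equation}

\smallskip\noindent\emph{Step 3: closing the estimate.}
Let $d=\dist(\cdot,\Gamma\cup\Lambda^c)$, and let $\chi$ be a smooth mollification at scale $1$ of $(1+(d-1)_+)^{-3}$. Then $\chi=1$ on $\Gamma\cup\Lambda^c$, $\chi$ is comparable to $(1+d)^{-3}$, and
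\[
|\Delta\chi|\le C\chi\one_\Lambda\ \text{ a.e.},\qquad\chi(y)\le C\chi(x)(1+|x-y|)^3 .
\]
In particular, $\omega*\chi\le C\chi$. Put $J=\int\chi p<\infty$ and $I=\int_{\Lambda^{+1}}\chi r^2$. Integrate \eqref{hminus} over $\Lambda$ and \eqref{hplus} over $\Lambda^{+1}$, with weight $\chi$. Using $\log^2(2+s)\le\delta s+C_\delta$ and $r\ge1$, we obtain, for every $\delta>0$,
\[
\E\int_\Lambda\chi h^2\le C_\delta I+\delta J .
\]
On the other hand, the equation for $h$ gives $\int\chi\,d(X-\mu)=\frac1{2\pi}\int h\,(w\chi-\Delta\chi)$. Hence
\[
J\le C\int_\Lambda\chi\,(1+\E h^2).
\]
For small $\delta$, these two inequalities yield $J+\E\int_\Lambda\chi h^2\le CI$.

Finally, $\dist(\cdot,\Gamma)\le d+K+1$ on $\Lambda^{+1}$, because $\partial\Lambda\subset\Gamma^{+K}$. By \eqref{rlip} and $|\Gamma^{+s}|\le Cs^2|\Gamma^{+1}|$,
\[
I\le C\sup_\Gamma r^2\int\frac{\log^2(2+\dist(y,\Gamma))}{(1+\dist(y,\Gamma))^3}\,dy\le C|\Gamma^{+1}|\sup_\Gamma r^2 .\qquad\qed
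\]

\subsection{Proof of Proposition~\ref{canon}}

Write $\Xi_t=\Xi(\mu,\lambda,t\one_\Gamma)$, and note that $|\Gamma|$ is comparable to $\sqrt N$. Let $A_0$ be a large constant, and define
\[
a=A_0\log N,\qquad t_0=\frac{2\pi}{a|\Gamma|}.
\]
For $t_0\le t\le1$ and $x\in\Gamma$, apply \eqref{rbound} with $E=\Gamma\cap B_s(x)$ and $s=\min\{1/t,\sqrt N\}$. This gives $r_{t\one_\Gamma}(x)\le C_{A_0}\log(2+1/t)$. By Lemma~\ref{cost},
\begin{equation}\label{t0}
\log\Xi_1\le\log\Xi_{t_0}+C_{A_0}\sqrt N .
\end{equation}
From now on $w=t_0\one_\Gamma$, and constants $C$ do not depend on $A_0$. By \eqref{rbound} with $E=\Gamma$ and by \eqref{Rbound}, both $r$ and $R$ are at most $a+C\log N$ on $\Lambda$. Proposition~\ref{local}, applied to $\Lambda$, then gives $\E|X|\le N^2$ for large $N$. Since $\int wh=2\pi(|X|-N)$, the mean of $h$ over $\Gamma$ is
\[
\bar h=a\,(|X|-N).
\]

We first show that $|X|=N$ with probability at least $\frac12$. By Jensen's inequality and \eqref{gnz},
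\[
\E e^{-2\beta\bar h}\le\frac1{|\Gamma|}\int_\Gamma\E e^{-2\beta h}\le N^Ce^{\beta a}.
\]
Hence $\PP(|X|<N)\le N^Ce^{-\beta a}\le\frac14$ if $A_0$ is large. Next let $T=2+\sum_i(1+e^{\beta e_i})$. By \eqref{gnz}, $T\le N^3$ with probability at least $\frac34$. On this event $H_i\le\frac a2+C\log N$ for all $i$. Lemma~\ref{maxp}, with $\eps_i=T^{-2}$ and a constant function $b$, gives
\[
\bar h\le\tfrac12e^{t_0/4}a+C\log N<a
\]
if $A_0$ and $N$ are large. So $|X|\le N$ on this event, and $\PP(|X|=N)\ge\frac12$.

Fix such an $A_0$, and let constants depend on it again. When $|X|=N$, the function $\sigma=wh/2\pi$ has integral zero, and $h-g*(X-\mu-\sigma)$ is constant. Expanding $F_0(X,\mu)$ around $\mu+\sigma$ and using \eqref{min}, we get
\[
F_0(X,\mu)-F_w(X,\mu)=\int h\sigma+\iint g(x-y)\sigma(x)\sigma(y)\,dx\,dy\le Ct_0\int_\Gamma h^2 .
\]
Here we used that the Hilbert--Schmidt norm of the kernel $g$ on $\Gamma$ is at most $C|\Gamma|\log N\le C/t_0$. By Proposition~\ref{local}, the right side has expectation $O(\log N)$. Jensen's inequality, conditionally on $|X|=N$, now gives
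\[
\Xi_0=\Xi_{t_0}\,\E\big[\one_{|X|=N}\,e^{-\beta(F_0-F_w)}\big]\ge N^{-C}\,\Xi_{t_0}.
\]
Together with \eqref{t0}, this proves the proposition. \qed

\begin{thebibliography}{99}\small

\bibitem{Am} Y. Ameur, A localization theorem for the planar Coulomb gas in an external field, \emph{Electron. J. Probab.} 26 (2021).

\bibitem{AR} Y. Ameur and J. L. Romero, The planar low temperature Coulomb gas: separation and equidistribution, \emph{Rev. Mat. Iberoam.} 39 (2023).

\bibitem{AS} S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} 49 (2021); arXiv:1906.09848.

\bibitem{Ast} K. Astala, Area distortion of quasiconformal mappings, \emph{Acta Math.} 173 (1994).

\bibitem{Bae} A. Baernstein II, Integral means, univalent functions and circular symmetrization, \emph{Acta Math.} 133 (1974).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} 23 (2019); arXiv:1609.08582.

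\bibitem{BL} J. Boursier and T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.

\bibitem{BKS} S.-S. Byun, N.-G. Kang and S.-M. Seo, Partition functions of determinantal and Pfaffian Coulomb gases with radially symmetric potentials, \emph{Comm. Math. Phys.} 401 (2023).

\bibitem{BYY} S.-S. Byun, M. Yang and E. Yoo, Free energy expansion of determinantal Coulomb gases in the quadratic fields with a point charge, arXiv:2605.29594.

\bibitem{CFTW} T. Can, P. J. Forrester, G. T\'ellez and P. Wiegmann, Exact and asymptotic features of the edge density profile for the one component plasma in two dimensions, \emph{J. Stat. Phys.} 158 (2015).

\bibitem{Fin} H. Finner, A generalization of H\"older's inequality and some probability inequalities, \emph{Ann. Probab.} 20 (1992).

\bibitem{GS} G. M. Graf and D. Schenker, On the molecular limit of Coulomb gases, \emph{Comm. Math. Phys.} 174 (1995).

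\bibitem{LS17} T. Lebl\'e and S. Serfaty, Large deviation principle for empirical fields of log and Riesz gases, \emph{Invent. Math.} 210 (2017).

\bibitem{LS18} T. Lebl\'e and S. Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{RS} M. Rosenzweig and S. Serfaty, Sharp commutator estimates of all order for Coulomb and Riesz modulated energies, arXiv:2407.15650.

\bibitem{RNS} S. Rota Nodari and S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems, \emph{Int. Math. Res. Not.} (2015).

\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Ser} S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59 (2023); arXiv:2003.11704.

\bibitem{SF} B.-J. Shen and P. J. Forrester, Large $N$ expansions of the partition function for Coulomb systems on the surface of a cylinder, arXiv:2609.12487.

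\bibitem{Th} E. Thoma, A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits, arXiv:2501.02733.

\bibitem{ZW} A. Zabrodin and P. Wiegmann, Large-$N$ expansion for the 2D Dyson gas, \emph{J. Phys. A} 39 (2006).

\end{thebibliography}

\end{document}
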